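\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumitem,hyperref}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Kb}{\overline{\mathbb{K}}}
\newcommand{\Ob}{\overline{\mathbb{O}}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\SB}{\mathbf{S}}
\newcommand{\ZB}{\mathbf{Z}}
\newcommand{\UB}{\mathbf{U}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\LC}{\mathcal{L}}
\newcommand{\EC}{\mathcal{E}}
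\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ad}{\operatorname{ad}}

\title{$\Lambda$-buildings associated to arbitrary reductive groups over $\Lambda$-valued fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\G$ be a connected reductive group over a field $\K$ with a valuation $\omega$ of arbitrary value group $\Lambda\neq0$. H\'ebert, Izquierdo and Loisel attached a building, in the sense of Bennett, to $\G(\K)$ when $\G$ is quasi-split and $\K$ is Henselian. We remove the first hypothesis and replace the second by a necessary and sufficient condition: the building exists if and only if no isotropic simple factor of $\G$ gains rank over the Henselization of $\K$. The proof does not use the classification of reductive groups. For complete real valuations, it is a uniform proof of the existence of Bruhat-Tits buildings.
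\end{abstract}

\tableofcontents

\section{Introduction}

Bruhat and Tits \cite{BT1,BT2} construct the building of a reductive group $\G$ over a real-valued field $\K$ in two stages. The first turns the valuation of $\K$ into a \textbf{valuation of the root group datum} of $\G(\K)$. The second turns this valuation into a space. If $\G$ is quasi-split, the first stage is a computation in explicit coordinates. Otherwise it is the main difficulty of the theory.

Valuations with values in a totally ordered abelian group $\Lambda$ of higher rank occur, for instance, on higher-dimensional local fields. Parshin \cite{Parshin} asked for a theory of buildings for reductive groups over such fields, and Bennett \cite{Bennett} introduced a suitable class of spaces, the \textbf{$\Lambda$-buildings}. In this article, we determine all the triples $(\K,\omega,\G)$ for which the Bruhat-Tits construction can be carried out.

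\subsection{Previously known cases}

\begin{enumerate}
\item Suppose $\Lambda\subset\R$. Tits \cite{Tits} conjectured that the building exists whenever $\K$ is complete. Classical groups, quasi-split groups and many further cases were treated in \cite{BT1,BT2,Rousseau,Weiss}. The proof was completed by M\"uhlherr, Struyve and Van Maldeghem \cite{MSV} and Struyve \cite{Struyve}. It depends on the classification of Tits indices, and it uses centers of bounded sets in complete CAT(0) spaces.
\item For arbitrary $\Lambda$, the special and projective linear groups were treated in \cite{Bennett,Parshin}. The work closest to ours is that of H\'ebert, Izquierdo and Loisel \cite{HIL}. Their main theorem covers split groups over all valued fields and quasi-split groups over Henselian fields. It also describes the projections obtained by coarsening the valuation.
\item Over real closed valued fields, buildings have been obtained from non-standard symmetric spaces by Kramer and Tent \cite{KT} and Appenzeller \cite{App}. These constructions are compared with the preceding ones in \cite{AFJ}.
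\end{enumerate}

\subsection{Main results}

Let $\K^h$ be a Henselization of $(\K,\omega)$. We prove the following (see Theorem~\ref{thmMain} for the precise statement).
\begin{itemize}
\item The root group datum of $\G(\K)$ has a valuation compatible with $\omega$ if and only if every $\K$-isotropic $\K$-simple factor of the adjoint group of $\G$ has the same rank over $\K$ and over $\K^h$.
\item When this condition holds, $\G(\K)$ acts on a building $\I(\K,\omega,\G)$, transitively on its apartments. Each coarsening of $\omega$ gives an equivariant projection whose fibers are products of a building and a vector space.
\end{itemize}
In particular, \emph{every connected reductive group over every Henselian valued field has a building}. There is no restriction on the value group, the residue field or the ramification, so all reductive groups over higher-dimensional local fields are covered. For complete real valuations, we obtain a proof of Tits' conjecture that is independent of the classification.

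For real valuations, the necessity of the rank condition is essentially a density argument, and we regard it as known (compare \cite[\S10]{BT1} and \cite{Rousseau}). In higher rank, $\K$ need not be dense in $\K^h$. For $\G=\mathrm{SL}_2(D)$, with $D$ a central division algebra, our criterion is Morandi's theorem \cite{Morandi}: $\omega$ extends to $D$ if and only if $D\otimes_\K\K^h$ is a division algebra.

\subsection{Structure of the paper}

In section~\ref{secStatement}, we define the only possible candidate for the valuation and state the main theorem. Section~\ref{secTools} contains three preliminary lemmas. In section~\ref{secLattices}, which is the heart of the paper, we construct invariant lattices in the Lie algebra, and in section~\ref{secValuation} we deduce that the rank condition is sufficient. Its necessity is proved in section~\ref{secNecessity}. Sections~\ref{secCO} and~\ref{secProjection} deal with the building and its projections. They rely on the abstract theory of \cite[\S\S4--6]{HIL}.

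\section{Valuations, buildings and statement of the main theorem}\label{secStatement}

Set $\Lambda=\omega(\K^\times)$ and $\Lambda_\Q=\Lambda\otimes\Q$. We fix a totally ordered $\Q$-vector space $R$ containing $\Lambda$ as a cofinal subgroup. For instance, $R$ may be $\Lambda_\Q$ or the Hahn product $\mathfrak R^{\mathrm{rk}(\Lambda)}$ used in \cite{HIL}. We refer to \cite{EP} for valuation theory and to \cite{BoT} for reductive groups.

\subsection{The standard apartment}

Let $\SB$ be a maximal $\K$-split torus of $\G$, with centralizer $\ZB$, normalizer $\mathbf N$, root system $\Phi$ and root groups $\UB_\alpha$. We write $G,Z,N,U_\alpha$ for the groups of $\K$-points. We assume $\Phi\neq\emptyset$, since otherwise the building is a point.

For $u\in U_\alpha\setminus\{1\}$, there are unique $u',u''\in U_{-\alpha}$ such that $m=m(u):=u'uu''$ lies in $N$. This element induces the reflection $r_\alpha$. With $M_\alpha=Zm(u)$, the system $(Z,(U_\alpha,M_\alpha)_{\alpha\in\Phi})$ is a generating root group datum of $G$ \cite[4.1.19]{BT2}. We have
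\begin{equation}\label{eqRotate}
m=u'uu''=(mu''m^{-1})\,u'\,u=u\,u''\,(m^{-1}u'm).
\end{equation}
Thus $m(u')=m(u'')=m(u)$. Also $m(u^{-1})=m(u)^{-1}$, and $m(nun^{-1})=nm(u)n^{-1}$ for $n\in N$.

Let $\G^\flat$ be the product of the $\K$-isotropic $\K$-simple factors of the adjoint group of $\G$. The map $\G\to\G^\flat$ identifies the root groups and respects $u\mapsto m(u)$. Let $V$ be the coweight lattice of $\Phi$, and set $\A=V\otimes R$ and $\A_0=V\otimes\Lambda_\Q$.

Suppose first that $\G=\G^\flat$, so that $V=X_*(\SB)$. The group $X^*_\K(\ZB)$ of $\K$-characters of $\ZB$ has finite index in $X^*(\SB)$. Hence each $z\in Z$ defines a vector $\nu(z)\in\A_0$ by
\[\chi(\nu(z))=-\omega(\chi(z))\qquad\text{for all }\chi\in X^*_\K(\ZB).\]
Since $N/Z$ is finite and $\A_0$ is uniquely divisible, $\nu$ extends to an affine action of $N$ on $\A_0$, and so on $\A$, whose linear part is the action of the Weyl group. The extension is unique up to a change of origin (compare \cite[\S7.4]{HIL}). For general $\G$, we let $N$ act through $\G^\flat$.

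\begin{lemma}\label{lemReflection}
If $n\in N\cap\langle U_\alpha,U_{-\alpha}\rangle$, then $\nu(n)$ is either a translation along $\alpha^\vee$ or a reflection $r_{\alpha,\lambda}:x\mapsto x-(\alpha(x)+\lambda)\alpha^\vee$ with $\lambda\in\Lambda_\Q$.
\end{lemma}

\begin{proof}
We may assume $\G=\G^\flat$. The element $n$ lies in the derived group of the centralizer $\mathbf L$ of the largest subtorus of $\ker\alpha$, so its linear part is $1$ or $r_\alpha$. The $\K$-characters of $\mathbf L$ are trivial on $n$, and they span the orthogonal of $\alpha^\vee$ in $X^*(\SB)\otimes\Q$. This settles the first case. In the second case, $\nu(n)^2$ is a translation along $\alpha^\vee$ fixed by $r_\alpha$. Hence $\nu(n)$ is an involution with linear part $r_\alpha$.
\end{proof}

\begin{definition}
The \textbf{canonical family} $\varphi=(\varphi_\alpha:U_\alpha\to\Lambda_\Q\cup\{\infty\})_{\alpha\in\Phi}$ is defined by $\varphi_\alpha(1)=\infty$ and $\nu(m(u))=r_{\alpha,\varphi_\alpha(u)}$ for $u\neq1$.

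A \textbf{root element} is an element $u\in U_\alpha\setminus\{1\}$ with $\alpha$ non-divisible; we call $\alpha$ its root. Its \textbf{depth} at $x\in\A$ is $\delta_x(u)=\alpha(x)+\varphi_\alpha(u)$. We set $D(u)=\{x\in\A\mid\delta_x(u)\geq0\}$. The sets $D(u)$ are the \textbf{half-apartments} of $\A$, and their boundaries are the \textbf{walls}.
\end{definition}

The properties of $m(u)$ give
\begin{equation}\label{eqDepth}
\delta_x(u^{-1})=\delta_x(u),\qquad\delta_x(u')=\delta_x(u'')=-\delta_x(u),\qquad\delta_{\nu(n)x}(nun^{-1})=\delta_x(u).
\end{equation}

\subsection{Valuations and buildings}

An \textbf{$R$-valuation} of the root group datum (\cite[6.2.1]{BT1}, \cite[\S4.2]{HIL}) is a family of maps $\psi_\alpha:U_\alpha\to R\cup\{\infty\}$ such that:
\begin{enumerate}[label=(V\arabic*),start=0]
\item each $\psi_\alpha$ takes at least three values;
\item each $U_{\alpha,\lambda}:=\psi_\alpha^{-1}([\lambda,\infty])$ is a subgroup, and $U_{\alpha,\infty}=\{1\}$;
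\item for $m\in M_\alpha$, the difference $\psi_{-\alpha}(u)-\psi_\alpha(mum^{-1})$ is independent of $u\in U_{-\alpha}\setminus\{1\}$;
\item if $\beta\notin\R_{<0}\alpha$, then $[U_{\alpha,\lambda},U_{\beta,\mu}]$ lies in the group generated by the $U_{i\alpha+j\beta,i\lambda+j\mu}$, where $i,j\in\Z_{>0}$ and $i\alpha+j\beta\in\Phi$;
\item $\psi_{2\alpha}=2\psi_\alpha$ on $U_{2\alpha}$ when $2\alpha\in\Phi$;
\item $\psi_{-\alpha}(u')=-\psi_\alpha(u)$ for $u\in U_\alpha\setminus\{1\}$.
\end{enumerate}
It is \textbf{compatible with $\omega$} if $\psi_\alpha(zuz^{-1})=\psi_\alpha(u)-\alpha(\nu(z))$ for all $z\in Z$ and $u\in U_\alpha$. By its definition and \eqref{eqDepth}, the canonical family satisfies this condition and all the axioms, \emph{except possibly} (V1) \emph{and} (V3).

We use the characterization of buildings given in \cite[Theorem 3.3]{BS} and recalled in \cite[\S3.2]{HIL}. A set covered by apartments is an \textbf{$R$-building} in the sense of Bennett if and only if:
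\begin{itemize}[leftmargin=3.5em]
\item[(A1)] each apartment is identified with $\A$, up to a given group of affine transformations (here $\nu(N)$);
\item[(A2)] the intersection of two apartments is a finite intersection of half-apartments, and it is fixed by an isomorphism between them;
\item[(A3)] any two points lie in an apartment;
\item[(GG)] any two germs of sectors at a common base point lie in an apartment;
\item[(CO)] any two sectors with opposite germs at a common base point lie in a unique apartment.
\end{itemize}
A \textbf{sector} of $\A$ based at $x$ is a set $x+C$, with $C$ an open vector chamber. Its \textbf{germ} is given by its intersections with the neighborhoods of $x$.

\subsection{Main theorem}

\begin{theorem}\label{thmMain}
Let $\K$ be a field with a non-trivial valuation $\omega$, and let $\G$ be a connected reductive $\K$-group. The following conditions are equivalent.
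\begin{enumerate}[label=(\alph*)]
\item The group $\G^\flat$ has the same rank over $\K$ and over $\K^h$.
\item The root group datum of $G$ has an $R$-valuation compatible with $\omega$.
\item The group $G$ acts on an $R$-building with apartment $\A$, in such a way that $N$ acts on $\A$ by $\nu$ and each root element $u$ has $D(u)$ as its set of fixed points in $\A$.
\end{enumerate}
In particular, they hold for every $\G$ if $\K$ is Henselian. Assume that they hold.
\begin{enumerate}[label=(\roman*)]
\item The compatible valuations are the families $(\varphi_\alpha+\alpha(x))_{\alpha\in\Phi}$, for $x\in\A$. The set $\I(\K,\omega,\G)$ defined in section~\ref{secCO} is a building as in (c). The group $G$ acts on it by isometries, and transitively on its apartments.
\item Let $R_0$ be a convex subgroup of $R$ with $0\neq R_0\neq R$, and let $\omega_1$ be the valuation $\omega$ modulo $R_0$. Then $\omega_1$ also satisfies (a), and there is a surjective $G$-equivariant map
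\[\pi:\I(\K,\omega,\G)\to\I(\K,\omega_1,\G)\]
onto the corresponding $R/R_0$-building. Each fiber $\pi^{-1}(X)$ is a product $\I_X\times(\Phi_X^\perp\otimes R_0)$, where $\Phi_X\subset\Phi$ is a root system, $\Phi_X^\perp$ is its orthogonal in $V$, and $\I_X$ is an $R_0$-building with root system $\Phi_X$.
\end{enumerate}
\end{theorem}

Let us describe the proof for Henselian $\K$. Instead of descending a building from a splitting field, we show that finitely many root elements of non-negative depth stabilize a common lattice in the Lie algebra. They certainly do so after being contracted enough, and we look at the smallest contraction that works. If it is non-trivial, the reductions of these elements generate a group that is not unipotent. On the other hand, we attach to each generator a degree. A convexity estimate shows that this degree lies in $[0,\frac12]$, while the classification of torsors on $\mathbb P^1_\K$ shows that it is an integer. So it vanishes, and this forces the group to be unipotent.

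The convexity estimate is a matrix form of the fact that a triangle in a CAT(0) space has an angle of at most $\pi/3$. The idea of using this fact for the existence problem comes from the minimal angle method of \cite{MSV}. Here the integrality of the degree takes the place of their hypothesis on the Tits index.

\section{Eigenvalues and rational curves over a Henselian field}\label{secTools}

\begin{notation}
In sections~\ref{secTools} to~\ref{secNecessity}, unless otherwise stated, we assume $\G=\G^\flat$ and regard $\G$ as a closed subgroup of $\GL(\g)$, where $\g=\bigoplus_{\beta\in\Phi\cup\{0\}}\g_\beta$ is its Lie algebra. Set $q=\dim\g$.

If $\alpha$ is non-divisible, a point $u$ of $\UB_\alpha$ can be written $u=1+\sum_{k\geq1}u_k$ with $u_k\g_\beta\subset\g_{\beta+k\alpha}$. We call the $u_k$ the \textbf{components} of $u$, and we set
\[{}^tu=1+\sum_{k\geq1}t^ku_k.\]
If $s$ is a point of $\SB$ and $t=\alpha(s)$, then ${}^tu=sus^{-1}$. Thus $(t,u)\mapsto{}^tu$ is a $\K$-morphism $\mathbb G_a\times\UB_\alpha\to\UB_\alpha$, and it is a homomorphism in $u$.
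\end{notation}

In this section and the next, $\K$ is Henselian, and we allow $\omega$ to be trivial. We extend $\omega$ to an algebraic closure $\Kb$, with valuation ring $\Ob$, maximal ideal $\m$ and residue field $\kappa$. A \textbf{graded lattice} is the $\Ob$-span of a basis of $\g\otimes\Kb$ consisting of weight vectors. An endomorphism is \textbf{homogeneous} if it maps each weight space into a weight space.

The first lemma plays the role that Parreau's theorem on groups of elliptic elements \cite{Parreau} plays in \cite{MSV}.

\begin{lemma}\label{lemShirshov}
Let $X$ be a finite set of homogeneous endomorphisms of $\g\otimes\Kb$. If all products of at most $2q$ elements of $X$ have their eigenvalues in $\Ob$, then some graded lattice is mapped into itself by every element of $X$.
\end{lemma}

\begin{proof}
We use Shirshov's theorem \cite{Shirshov}: a finitely generated algebra over a commutative ring is a finite module if it satisfies a monic multilinear identity of degree $d$ and all words of length at most $d$ in its generators are integral. The algebra $\Ob[X]$ satisfies the standard identity of degree $2q$, and the words in question are integral by the Cayley-Hamilton theorem. So, for any graded lattice $\LC_0$, the module $\Ob[X]\LC_0$ is finitely generated. It is graded, and its graded pieces are free because $\Ob$ is a valuation ring.
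\end{proof}

The second lemma is classical for real valuations; compare \cite{Prasad}.

\begin{lemma}\label{lemEigen}
For $z\in Z$, every eigenvalue of $z$ on $\g_\beta$ has valuation $-\beta(\nu(z))$.
\end{lemma}

\begin{proof}
In characteristic zero, we may replace $z$ by its semisimple part. In any characteristic, we may replace it by a power. So we may assume that $z$ generates a dense subgroup of a $\K$-torus. Together with $\SB$, this torus generates a $\K$-torus $\mathbf T$ whose maximal split subtorus is $\SB$. Since $\K$ is Henselian, the homomorphism $\chi\mapsto\omega(\chi(z))$ on $X^*(\mathbf T_{\Kb})$ is Galois-invariant. It therefore factors through restriction to $\SB$. It agrees with $-\nu(z)$ on $X^*_\K(\ZB)$, hence on all of $X^*(\SB)$.
\end{proof}

For $f\in\K(\tau)^\times$ and $\delta\in\Lambda_\Q$, let $n_\delta(f)$ be the number of zeros minus the number of poles of $f$ in the disc $\{\tau\in\Kb\mid\omega(\tau)>\delta\}$, counted with multiplicities. If $f=\sum a_i\tau^i$ is a Laurent polynomial and $\omega(a_i)+i\delta$ is minimal for a single index $i_0$, then the Newton polygon gives $n_\delta(f)=i_0$.

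\begin{lemma}\label{lemDegree}
Let $z\in\ZB(\K(\tau))$ and $\delta\in\Lambda_\Q$. There is $\lambda\in X_*(\SB)$ such that $n_\delta(\chi(z))=\chi(\lambda)$ for all $\chi\in X^*_\K(\ZB)$.
\end{lemma}

Here and below, $\chi(\lambda)\in\Z$ denotes the pairing of a character with a cocharacter.

\begin{proof}
Let $B$ be a finite set of closed points of $\mathbb P^1_\K$ outside which $z$ is regular. Since $\K$ is Henselian, the disc is Galois-stable. So $B=B_1\sqcup B_2$, with $B_1$ inside the disc and $B_2$ outside it. Glue the trivial $\ZB$-torsors on $\mathbb P^1\setminus B_1$ and $\mathbb P^1\setminus B_2$ by means of $z$. The line bundle attached to the resulting torsor by $\chi$ has degree $n_\delta(\chi(z))$, up to a sign independent of $\chi$.

By the Grothendieck-Harder theorem over an arbitrary field (see \cite{Gille,Anschutz}), a Zariski-locally trivial torsor on $\mathbb P^1_\K$ under a connected reductive group is induced from $\mathcal O(1)$ by a cocharacter of a maximal split torus. We apply this to $\ZB$, whose maximal split torus is $\SB$.
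\end{proof}

\section{Invariant lattices}\label{secLattices}

We say that $g$ \textbf{stabilizes} a lattice $\LC$ if $g\LC=\LC$. We write $g\equiv1$ if moreover $g$ acts trivially on $\LC/\m\LC$. A point of a root group stabilizes a graded lattice if and only if all its components map that lattice into itself. This section is devoted to the following statement.

\begin{proposition}\label{propLattice}
Let $x\in\A_0$ and let $\Sigma$ be a finite set of root elements of non-negative depth at $x$. There is a graded lattice stabilized by $\Sigma$ on which $u\equiv1$ for every $u\in\Sigma$ of positive depth.
\end{proposition}

\subsection{A unipotence criterion}

In this subsection, we assume that $\Lambda_\Q$ has a smallest non-zero convex subgroup $\Lambda_0$. We identify $\Lambda_0$ with a $\Q$-subspace of $\R$.

\begin{proposition}\label{propUnipotent}
Let $\LC$ be a graded lattice, and let $c\in\Kb$ satisfy $0<\omega(c)\in\Lambda_0$. Let $\EC\subset\G(\Kb)$ be a set such that, for every $e\in\EC$:
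\begin{enumerate}[label=(E\arabic*)]
\item $e={}^tv$ for a root element $v\in U_\alpha$ and some $t\in\Kb$ with $\omega(t)\in\Lambda_0$;
\item there are $e',e''\in\EC\cap\UB_{-\alpha}(\Kb)$ such that $e'ee''$ normalizes $\SB$, induces $r_\alpha$ and stabilizes $\LC$;
\item ${}^ce$ stabilizes $\LC$.
\end{enumerate}
Let $\bar e$ be the image of ${}^ce$ in $\GL(\LC/\m\LC)$. Then the Zariski closure $H$ of the monoid generated by the ${}^t\bar e$, for $e\in\EC$ and $t\in\kappa$, is a unipotent group.
\end{proposition}

\begin{proof}
A closed submonoid of an algebraic group is a subgroup. The group $H$ is connected, since each product of generators lies in an irreducible family containing $1$. Fix $e\in\EC$, with root $\alpha$. It suffices to prove that all the ${}^t\bar e$ lie in the unipotent radical of $H$.

Choose $\mu=l\mu'+\alpha^\vee\in X_*(\SB)$, where $\mu'$ is generic in $\ker\alpha$ and $l$ is large. Then $\mu$ takes distinct values on $\Phi\cup\{0\}$. Order a graded basis of $\LC$ so that its weights $\beta_1,\dots,\beta_q$ are non-increasing on $\mu$. The indices whose weights lie in a given class modulo $\Q\alpha$ form an interval, which we call a \textbf{block}. The matrix $e$ is block diagonal. Set
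\[\xi_i=\tfrac12\beta_i(\alpha^\vee),\qquad\xi=(\xi_1,\dots,\xi_q)\in\R^q,\qquad t^\xi=\operatorname{diag}(t^{\xi_1},\dots,t^{\xi_q}).\]
Then $\xi$ is non-increasing on each block, and ${}^te=t^\xi et^{-\xi}$ for any choice of $t^{1/2}$. We use the standard scalar product on $\R^q$.

Call $j$ a \textbf{cut} if $j=q$ or $\beta_j\neq\beta_{j+1}$. For a cut $j$, let $\Delta_j$ be the leading principal minor of size $j$. It does not depend on the graded basis, and it is defined over $\K$. Its restriction to $\ZB$ is a $\K$-character $\chi_j$, whose restriction to $\SB$ is $\beta_1+\dots+\beta_j$.

We shall use the following facts \cite[2.1.8, 2.1.9]{CGP}. Let $F\subset\GL_q$ be a smooth connected closed subgroup containing the image of $\mu$. Multiplication identifies $U_F(-\mu)\times Z_F(\mu)\times U_F(\mu)$ with an open subset $\Omega_F$ of $F$, and $\Omega_F=F\cap\Omega_{\GL_q}$. Thus $\Omega_F$ is the set where $\Delta_j\neq0$ for all cuts $j$. A quotient map sends each of the three factors onto the corresponding factor of the quotient.

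\paragraph{First step: a convexity estimate.}
Let $\Xi_j$ be the sum of the $j$ largest coordinates of $\xi$. We claim that every $j\times j$ minor of ${}^t\bar e$ has degree at most $\Xi_j$ in $t$.

Set $m=e'ee''$. Conjugating this relation by an element $s\in\SB(\Kb)$ with $\alpha(s)=c^{-1}$ gives
\[{}^{c}e'\cdot{}^{1/c}e\cdot{}^ce''=\alpha^\vee(c^{-1})\,m.\]
The elements ${}^ce'$, ${}^ce''$ and $m$ stabilize $\LC$. So the $j\times j$ minors of ${}^{1/c}e$ have valuation at least $-2\Xi_j\,\omega(c)$. Each $j\times j$ minor of ${}^te=t^\xi et^{-\xi}$ is a monomial $at^k$, and we obtain
\[\omega(ac^k)=\omega(ac^{-k})+2k\,\omega(c)\geq2(k-\Xi_j)\,\omega(c).\]
This is positive if $k>\Xi_j$, which proves the claim.

Apply the Bruhat decomposition in each block to write $\bar e=b_1\sigma b_2$. Here $b_1,b_2$ are lower triangular, $\sigma$ is a permutation matrix, and all three are block diagonal. Then
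\begin{equation}\label{eqBruhat}
{}^t\bar e=b_1(t)\,t^\eta\sigma\,b_2(t),\qquad\text{where }\eta=\xi-\sigma\xi\text{ and }b_i(t)=t^\xi b_it^{-\xi}.
\end{equation}
The matrices $b_i(t)^{\pm1}$ have entries in $\kappa[t^{-1/2}]$. By the Cauchy-Binet formula, the largest degree of a $j\times j$ minor of ${}^t\bar e$ is therefore the sum of the $j$ largest coordinates of $\eta$. Both $\xi$ and $\eta$ have sum zero, so the claim says that $\xi$ majorizes $\eta$. By Karamata's inequality, $\|\eta\|^2\leq\|\xi\|^2$. Since $\|\xi-\eta\|=\|\xi\|$, we get
\begin{equation}\label{eqHalf}
\langle\xi,\eta\rangle=\tfrac12\|\eta\|^2\leq\tfrac12\|\xi\|^2.
\end{equation}

\paragraph{Second step: integrality of the degrees.}
Let $e^{(1)},\dots,e^{(r)}\in\EC$, and set $e^{(0)}=e$. For each cut $j$, consider the polynomial
\[P_j(t_0,\dots,t_r)=\Delta_j\big({}^{t_0}\bar e^{(0)}\cdots{}^{t_r}\bar e^{(r)}\big)\in\kappa[t_0,\dots,t_r].\]
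Its constant term is $1$. Let $d_j$ be its degree in $t_0$. We claim that there is $\lambda\in X_*(\SB)$ with
\begin{equation}\label{eqIntegral}
d_j=\chi_j(\lambda)\qquad\text{for every cut }j.
\end{equation}

Let $a_j\in\Z^{r+1}$ be the exponent of the lexicographically leading monomial of $P_j$, so that its first coordinate is $d_j$. By (E1), we can write ${}^ce^{(i)}={}^{s_i}v^{(i)}$, where $v^{(i)}$ is a root element and $\omega(s_i)\in\Lambda_0$. The polynomial
\[Q_j(T_0,\dots,T_r)=\Delta_j\big({}^{T_0}v^{(0)}\cdots{}^{T_r}v^{(r)}\big)=\sum_a Q_{j,a}T^a\]
has coefficients in $\K$. Moreover, $Q_j(s_0t_0,\dots,s_rt_r)$ has coefficients in $\Ob$ and reduces to $P_j$. It follows that there is a non-empty open set $O\subset\R^{r+1}$ with the following property: for all $\gamma\in O\cap\Lambda_0^{r+1}$ and all cuts $j$, the quantity $\omega(Q_{j,a})+\langle a,\gamma\rangle$ is minimal only at $a=a_j$. Indeed, take $\gamma_i=\omega(s_i)-\varepsilon_i$ with $1\gg\varepsilon_0\gg\dots\gg\varepsilon_r>0$.

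Let $p\in\Z^{r+1}$ lie in the open cone $\R_{>0}O$. Since $\Lambda_0$ is dense in $\R$, there is $\delta\in\Lambda_0$ with $\delta p\in O$. Set
\[g={}^{\tau^{p_0}}v^{(0)}\cdots{}^{\tau^{p_r}}v^{(r)}\in\G(\K(\tau)).\]
By the choice of $O$, the Laurent polynomial $\Delta_j(g)$ is non-zero and $n_\delta(\Delta_j(g))=\langle a_j,p\rangle$. Thus $g$ lies in $\Omega_\G$. Since $Z_\G(\mu)=\ZB$, the middle factor $z$ of $g$ lies in $\ZB(\K(\tau))$, and $\Delta_j(g)=\chi_j(z)$. By Lemma~\ref{lemDegree}, the tuple $(\langle a_j,p\rangle)_j$ belongs to the group $\{(\chi_j(\lambda))_j\mid\lambda\in X_*(\SB)\}$.

The integral points of a non-empty open cone generate $\Z^{r+1}$. So the same conclusion holds for every $p\in\Z^{r+1}$. Taking $p=(1,0,\dots,0)$ gives \eqref{eqIntegral}.

\paragraph{Third step: the degrees vanish.}
In \eqref{eqBruhat}, the matrix $b_1(t)$ is lower triangular with constant diagonal, and $b_2(t)$ contains no positive power of $t$. Hence
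\[0\leq d_j\leq\eta_1+\dots+\eta_j\qquad\text{for every cut }j.\]
If $j$ is the end of a block, the right-hand side is zero, and so is $d_j$. Let $J$ be the set of the other cuts. For $j\in J$ we have $\xi_j>\xi_{j+1}$. By \eqref{eqIntegral} and summation by parts,
\[0\leq\sum_{i=1}^q\xi_i\,\beta_i(\lambda)=\sum_{j\in J}(\xi_j-\xi_{j+1})\,d_j\leq\sum_{j\in J}(\xi_j-\xi_{j+1})(\eta_1+\dots+\eta_j)=\langle\xi,\eta\rangle.\]
The bilinear form $\sum_i\beta_i\otimes\beta_i$ is invariant under $r_\alpha$, so $\alpha^\vee$ is orthogonal to $\ker\alpha$ for this form. Since $\lambda-\frac12\alpha(\lambda)\alpha^\vee\in\ker\alpha$, the first sum equals $\alpha(\lambda)\|\xi\|^2$. With \eqref{eqHalf}, we obtain
\[0\leq\alpha(\lambda)\leq\tfrac12.\]
But $\alpha(\lambda)$ is an integer. So it is zero, and all the $d_j$ vanish. Since $e^{(1)},\dots,e^{(r)}$ were arbitrary,
\begin{equation}\label{eqInvariant}
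\Delta_j({}^t\bar e\,h)=\Delta_j(h)\qquad\text{for all }h\in H,\ t\in\kappa\text{ and all cuts }j.
\end{equation}

\paragraph{Fourth step: conclusion.}
The cocharacter $\mu$ acts on $\LC/\m\LC$ through the grading and normalizes $H$. Set $H^+=H\cdot\mu(\mathbb G_m)$. Its unipotent radical is contained in that of $H$; let $F$ be its reductive quotient. By \eqref{eqInvariant}, left multiplication by ${}^t\bar e$ preserves $\Omega_{H^+}$. So the image $y$ of ${}^t\bar e$ in $F$ lies in the closed subgroup $P'=\{g\in F\mid g\Omega_F=\Omega_F\}$.

This subgroup contains the parabolic subgroup $P^-=U_F(-\mu)Z_F(\mu)$, and it is contained in $\Omega_F$. Hence $P^-\backslash P'$ is a connected projective subvariety of the affine variety $P^-\backslash\Omega_F\simeq U_F(\mu)$. Therefore $P'=P^-$. Since $\alpha(\mu)>0$, we also have $y\in U_F(\mu)$, and thus $y=1$.
\end{proof}

\subsection{Proof of Proposition~\ref{propLattice}}

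We take $x$ as the origin and write $\delta(u)$ for the depth. The proposition is equivalent to the following assertion.
\begin{itemize}
\item[(S)] The eigenvalues of every product of components of elements of $\Sigma$ lie in $\Ob$. They lie in $\m$ if one of the factors comes from an element of positive depth.
\end{itemize}
Indeed, the proposition clearly implies (S). Conversely, assume (S), and divide the components of the elements of positive depth by a scalar of small positive valuation. The finitely many products of length at most $2q$ still have their eigenvalues in $\Ob$, and Lemma~\ref{lemShirshov} gives the lattice.

Choose a finitely generated subfield of $\K$ over which $\G$, $\SB$, $\Sigma$ and representatives of $N/Z$ are defined, and over which $\SB$ splits. Enlarge it so that the translation parts of these representatives have coordinates in the divisible hull of its value group. Its Henselization in $\K$ has a valuation of finite rank, and $\SB$ is a maximal split torus over it. So, to prove (S), we may assume that $\omega$ has finite rank.

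We argue by induction on this rank. For the trivial valuation there is nothing to prove. Otherwise, let $\Lambda_0$ be the smallest non-zero convex subgroup of $\Lambda_\Q$, and let $\omega_1$ be $\omega$ modulo $\Lambda_0$. This valuation is Henselian, and its canonical family is $\varphi$ modulo $\Lambda_0$. Set
\[\Sigma_0=\{u\in\Sigma\mid\delta(u)\in\Lambda_0\}.\]
Apply the induction hypothesis to $\omega_1$ and the set $\Sigma\cup\{u',u''\mid u\in\Sigma_0\}$. We get a graded lattice $\LC_1$ over the valuation ring of $\omega_1$ in $\Kb$. If a product of components involves an element of $\Sigma\setminus\Sigma_0$, its eigenvalues have positive valuation for $\omega_1$, hence for $\omega$. It remains to prove (S) for $\Sigma_0$.

For $u\in\Sigma_0$ with root $\alpha$, choose $t_u\in\Kb$ with $\omega(t_u)=-\delta(u)$. Set
\[\hat u={}^{t_u}u,\qquad\hat u'={}^{1/t_u}u',\qquad\hat u''={}^{1/t_u}u'',\qquad\hat m_u=\hat u'\hat u\hat u''=\alpha^\vee(t_u)\,m(u).\]
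Let $E$ be the finite set of all the $\hat u,\hat u',\hat u''$. Let $M$ be the group generated by the $\hat m_u$, and let $\EC$ be the set of $M$-conjugates of elements of $E$.

The action $\nu$ extends to $\SB(\Kb)N$, where $\SB(\Kb)$ acts by the translations given by the same formula as before. The $\hat m_u$ fix the origin. So every element of $M$ has a power of the form $sz$, with $s\in\SB(\Kb)$, $z\in Z$ and $\nu(s)+\nu(z)=0$. By Lemma~\ref{lemEigen}, the eigenvalues of the elements of $M$ are units.

For $c\in\Kb^\times$, consider the finite set of homogeneous endomorphisms
\[X_c=\{c^ke_k\mid e\in E,\ k\geq1\}\cup\{\hat m_u^{\pm1}\mid u\in\Sigma_0\}.\]
The hypothesis of Lemma~\ref{lemShirshov} for $X_c$ is a finite list of inequalities $k\,\omega(c)+\omega(\zeta)\geq0$. Here $\zeta$ is a non-zero eigenvalue of a word in $X_1$, and $k\geq0$ is the total exponent of $c$ in the corresponding word in $X_c$. We have just seen that the inequalities with $k=0$ hold. Hence there is a smallest value $\rho\geq0$ of $\omega(c)$ for which they all hold. Since $X_1$ maps $\LC_1$ into itself, we have $\omega_1(\zeta)\geq0$, and so $\rho\in\Lambda_0$. Fix $c$ with $\omega(c)=\rho$, and a graded lattice $\LC$ that $X_c$ maps into itself.

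Suppose that $\rho>0$. The lattice $\LC$ is stabilized by $M$, so $\EC$ satisfies (E3). It satisfies (E2) by \eqref{eqRotate}, and (E1) because $\omega(t_u)\in\Lambda_0$. By Proposition~\ref{propUnipotent}, the group $H$ is unipotent. It is normalized by $M$. So the flag of iterated fixed spaces of $H$ in $\LC/\m\LC$ is stable under $M$, and the reduction of each $c^ke_k$ maps every step of this flag into the preceding one. Every word in $X_c$ containing a factor $c^ke_k$ is thus nilpotent modulo $\m$. All the inequalities with $k>0$ are then strict, contrary to the minimality of $\rho$.

Therefore $\rho=0$, and the components $\hat u_k$ map $\LC$ into itself. Since $u_k=t_u^{-k}\hat u_k$ and $\omega(t_u^{-1})=\delta(u)$, this proves (S) for $\Sigma_0$. \qed

\section{Valuation for arbitrary reductive groups}\label{secValuation}

\begin{lemma}\label{lemNontrivial}
Let $w$ be a root element. If $w$, $w'$ and $w''$ stabilize a graded lattice, then $w\not\equiv1$ on this lattice.
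\end{lemma}

\begin{proof}
Otherwise $m(w)$ and $w'w''$ have the same reduction. Let $\alpha$ be the root of $w$. The diagonal block of $m(w)$ on $\g_\alpha$ is zero, while that of $w'w''$ is the identity.
\end{proof}

\begin{proposition}\label{propSufficient}
Let $\G$ be any connected reductive $\K$-group satisfying condition (a) of Theorem~\ref{thmMain}. Then the canonical family is a valuation.
\end{proposition}

\begin{proof}
Only (V1) and (V3) have to be checked, so we may assume $\G=\G^\flat$. By (a), $\SB$ is a maximal split torus over $\K^h$, and the canonical family over $\K^h$ restricts to the one over $\K$. We may therefore assume that $\K$ is Henselian. Recall from \eqref{eqDepth} that if $w$ has depth zero at a point, then so do $w'$ and $w''$.

\paragraph{Axiom (V1).}
By (V4), we may assume that $\alpha$ is non-divisible. Let $u,v\in U_\alpha\setminus\{1\}$, and suppose that $w=uv^{-1}$ satisfies $\varphi_\alpha(w)<\min(\varphi_\alpha(u),\varphi_\alpha(v))$. Choose $x\in\A_0$ with $\delta_x(w)=0$, and apply Proposition~\ref{propLattice} to $\{u,v,w',w''\}$. We get $u\equiv1$ and $v\equiv1$, hence $w\equiv1$. This contradicts Lemma~\ref{lemNontrivial}.

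\paragraph{Axiom (V3) for non-collinear roots.}
Let $u\in U_\alpha$ and $v\in U_\beta$ be non-trivial. Let $\Psi$ be the set of roots $i\alpha+j\beta$ with $i,j\geq1$, from which we remove the doubles of such roots. The elements of $\Psi$ lie on distinct rays, and we can write $[u,v]=\prod_{\gamma\in\Psi}w^{(\gamma)}$ with $w^{(\gamma)}\in U_\gamma$. Choose $x\in\A_0$ at which $u$ and $v$ have depth zero. We must show that each non-trivial $w^{(\gamma)}$ has non-negative depth at $x$.

Suppose not. Take $y\in V\otimes\Q$ with $\alpha(y)=\beta(y)=1$. Let $\varepsilon>0$ be the smallest element of $\Lambda_\Q$ such that all these depths are non-negative at $x+\varepsilon y$. At this point, $u$ and $v$ have positive depth, and one of the factors, say $w$, has depth zero. Proposition~\ref{propLattice} gives a graded lattice stabilized by all the $w^{(\gamma)}$ and by $w',w''$, on which $u\equiv1$ and $v\equiv1$.

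By Lemma~\ref{lemNontrivial}, $w\not\equiv1$. Among the roots $\gamma=i\alpha+j\beta$ with $w^{(\gamma)}\not\equiv1$, choose the one with $j/i$ minimal. Modulo $\m$, the terms of the product whose weight lies in $\Q_{>0}\gamma$ are exactly the components of $w^{(\gamma)}$. Hence $[u,v]\not\equiv1$, a contradiction.

\paragraph{Axiom (V3) for collinear roots.}
The only non-trivial case is $\beta=\alpha$ with $2\alpha\in\Phi$. Let $u,v\in U_\alpha$ and $w=[u,v]\in U_{2\alpha}$. Suppose that
\begin{equation}\label{eqAbsurd}
\varphi_{2\alpha}(w)<\varphi_\alpha(u)+\varphi_\alpha(v).
\end{equation}
Differentiating ${}^tu$ and ${}^tv$ at $t=0$, we get $u_1=\ad X$ and $v_1=\ad Y$ with $X,Y\in\g_\alpha$. Then $w_2=u_1v_1-v_1u_1=\ad[X,Y]$. Similarly, $w'$ lies in the vector group $U_{-2\alpha}$, and $w'_2=\ad F$ with $F\in\g_{-2\alpha}$.

The elements $w',w,w''$ preserve $\g_\alpha\oplus\g_{-\alpha}$. On this space, $m=m(w)$ has the matrix
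\[\begin{pmatrix}1&0\\w_2'&1\end{pmatrix}\begin{pmatrix}1&w_2\\0&1\end{pmatrix}\begin{pmatrix}1&0\\w_2''&1\end{pmatrix}.\]
Since $m$ exchanges the two summands, the diagonal blocks $1+w_2w_2''$ and $1+w_2'w_2$ vanish. It follows that, on $\g_\alpha$, we have $m=w_2''=w_2'$ and $w_2w_2'=-1$. As $3\alpha\notin\Phi$, the endomorphism $\ad[F,[X,Y]]=w_2'w_2-w_2w_2'$ is the identity on $\g_\alpha$. The Jacobi identity now gives
\[A+B=1\text{ on }\g_\alpha,\qquad\text{where }A=\ad[X,mY]\text{ and }B=\ad[mX,Y].\]

Set $\tilde v=mvm^{-1}\in U_{-\alpha}$, so that $A=u_1\tilde v_1-\tilde v_1u_1$. By \eqref{eqDepth}, we have $\varphi_{-\alpha}(\tilde v)=\varphi_\alpha(v)-\varphi_{2\alpha}(w)$. By \eqref{eqAbsurd}, there is then a point at which $u$ and $\tilde v$ both have positive depth. Proposition~\ref{propLattice} shows that the eigenvalues of $A$ lie in $\m$. Exchanging $u$ and $v$, the same holds for $B$. This is impossible, since $B=1-A$ on $\g_\alpha$.
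\end{proof}

\section{Necessity of the rank condition}\label{secNecessity}

In this section, $\K$ is an arbitrary valued field.

\subsection{Uniqueness of the valuation}

\begin{lemma}\label{lemUnique}
Let $\G$ be any connected reductive $\K$-group. Every $R$-valuation $\psi$ compatible with $\omega$ has the form $(\varphi_\alpha+\alpha(x))_{\alpha\in\Phi}$ for some $x\in\A$.
\end{lemma}

\begin{proof}
For a root element $u\in U_\alpha$ and for $v\in U_\beta$, any valuation satisfies
\[\psi_{r_\alpha(\beta)}\big(m(u)\,v\,m(u)^{-1}\big)=\psi_\beta(v)-\beta(\alpha^\vee)\psi_\alpha(u)\]
(\cite[6.2.7]{BT1}, \cite[\S4.2]{HIL}). The family $\varphi$ satisfies the same identity, by \eqref{eqDepth}. If $\tilde u\in U_\alpha\setminus\{1\}$, conjugation by $z=m(u)m(\tilde u^{-1})\in Z$ therefore adds $2(\psi_\alpha(u)-\psi_\alpha(\tilde u))$ to $\psi_\alpha$, and similarly for $\varphi_\alpha$. Both amounts equal $-\alpha(\nu(z))$. So $\psi_\alpha-\varphi_\alpha$ is a constant $c_\alpha$ on $U_\alpha\setminus\{1\}$.

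These constants satisfy $c_{r_\alpha(\beta)}=c_\beta-\beta(\alpha^\vee)c_\alpha$ and $c_{2\alpha}=2c_\alpha$. Choose $x$ with $\alpha(x)=c_\alpha$ for all simple roots. Then this equality holds for all roots.
\end{proof}

\subsection{The canonical family as the valuation of a polynomial}

Let $\alpha$ be non-divisible, and let $\beta\in\{\alpha,2\alpha\}$ be its largest multiple in $\Phi$. Fix bases of $\g_\beta$ and $\g_{-\beta}$. For a point $u$ of $\UB_\alpha$, let $f_\alpha(u)$ be the determinant of the block $\g_{-\beta}\to\g_\beta$ of $u$. This is a regular function defined over $\K$, and
\[f_\alpha({}^tu)=t^df_\alpha(u),\qquad\text{where }d=\beta(\alpha^\vee)\dim\g_\beta\geq2.\]
If $u\in U_\alpha\setminus\{1\}$, then $u$ and $m(u)=u'uu''$ have the same block $\g_{-\beta}\to\g_\beta$. So $f_\alpha(u)\neq0$. Moreover, $f_\alpha(u)/f_\alpha(\tilde u)$ is the determinant of $m(u)m(\tilde u)^{-1}\in Z$ on $\g_\beta$. Hence
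\[\omega(f_\alpha(u))=d\,\varphi_\alpha(u)+\text{constant}.\]
Thus $\varphi_\alpha$ satisfies (V1) if and only if the following property holds for $\mathbb L=\K$:
\begin{itemize}[leftmargin=3.5em]
\item[$(\mathrm P_{\mathbb L})$] $f_\alpha$ does not vanish on $\UB_\alpha(\mathbb L)\setminus\{1\}$, and $\omega(f_\alpha(uv^{-1}))\geq\min\big(\omega(f_\alpha(u)),\omega(f_\alpha(v))\big)$ for all $u,v\in\UB_\alpha(\mathbb L)$.
\end{itemize}

\begin{lemma}\label{lemZero}
If the rank of $\G$ increases over an extension $\mathbb L$ of $\K$, then some $f_\alpha$ vanishes at a point of $\UB_\alpha(\mathbb L)\setminus\{1\}$.
\end{lemma}

\begin{proof}
Let $\SB'\supsetneq\SB_{\mathbb L}$ be a maximal $\mathbb L$-split torus. It lies in $\ZB_{\mathbb L}$, and it contains a non-trivial subtorus $\SB''$ on which all $\K$-characters of $\ZB$ are trivial. The functions $f_\alpha$ are invariant under conjugation by $\SB''$. The group $\G=\G^\flat$ is adjoint and generated by the $\UB_\alpha$, so $\SB''$ fails to centralize some $\UB_\alpha$. Hence $\UB_\alpha$ contains the root group of a root of $\SB'$ that is non-trivial on $\SB''$. A non-trivial $\mathbb L$-point $u$ of this root group is contracted to $1$ by a cocharacter of $\SB''$. Therefore $f_\alpha(u)=f_\alpha(1)=0$.
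\end{proof}

\subsection{Passing to the Henselization}

We fix $\alpha$ and write $f=f_\alpha$ and $\UB=\UB_\alpha$. The next lemma compensates for the fact that $\K$ need not be dense in $\K^h$.

\begin{lemma}\label{lemStep}
Let $\mathbb L/\K$ be an extension of valued fields of finite degree $n$. Let $\omega_1$ be a coarsening of $\omega$, with residue field extension $\ell/k$, and let $\bar\omega$ be the valuation induced by $\omega$ on $\ell$. Assume that $\ell/k$ is separable of degree $n$, that $\bar\omega$ is non-trivial, and that $k$ is dense in $\ell$. Then $(\mathrm P_\K)$ implies $(\mathrm P_{\mathbb L})$.
\end{lemma}

\begin{proof}
Let $\mathcal O$ be the valuation ring of $\omega_1$ in $\K$. A bar denotes reduction for $\omega_1$. The field $k$ is infinite, so there is $\bar\theta\in\ell$ such that each of $\bar\theta,\bar\theta^2,\dots,\bar\theta^d$ generates $\ell$ over $k$: this is a non-empty Zariski-open condition. Lift $\bar\theta$ to $\theta\in\mathbb L$, and set $b_i=\theta^{i-1}$ for $1\leq i\leq n$. For $1\leq j\leq d$, the family $(\bar b_i^{\,j})_i$ is a basis of $\ell/k$, and $(b_i^j)_i$ is a basis of $\mathbb L/\K$.

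The groups $\UB/\UB_{2\alpha}$ and $\UB_{2\alpha}$ are vector groups, on which $v\mapsto{}^tv$ is multiplication by $t$ and by $t^2$. The second one is central in $\UB$ (and trivial if $2\alpha\notin\Phi$). Using the bases $(b_i)$ and then $(b_i^2)$, we can thus write any $u\in\UB(\mathbb L)\setminus\{1\}$ as
\[u=u(b),\qquad\text{where }u(t)={}^{t_1}v^{(1)}\cdots{}^{t_n}v^{(n)}\text{ and }v^{(i)}\in\UB(\K).\]
Among the $f(v^{(i)})$, choose one, say $y$, with $\omega_1(y)$ minimal. Then $y\neq0$. By $(\mathrm P_\K)$, the set
\[\mathcal G=\{w\in\UB(\K)\mid f(w)\in y\mathcal O\}\]
is a group, and it contains $u(\mathcal O^n)$. For $w\in\mathcal G$, the polynomial $P_w(t)=y^{-1}f(u(t)w)$ maps $\mathcal O^n$ into $\mathcal O$. As $k$ is infinite, its coefficients lie in $\mathcal O$.

\medskip\noindent\textbf{Claim:} $\bar P_1(\bar b)\neq0$.

\medskip
Suppose that $\bar P_1(\bar b)=0$. For $s\in k$, $a\in k^n$ and $w\in\mathcal G$, property $(\mathrm P_\K)$ gives
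\[\bar\omega\big(\bar P_w(sa)\big)\geq\min\big(\bar\omega(s^d\bar P_1(a)),\ \bar\omega(\bar P_w(0))\big).\]
Letting $a$ tend to $\bar b$, we get $\bar\omega(\bar P_w(s\bar b))\geq\bar\omega(\bar P_w(0))$ for all $s\in k$. The polynomial $s\mapsto\bar P_w(s\bar b)$ is bounded on $k$, hence constant.

Let $j\geq1$ be the smallest integer such that some pure power $t_i^j$ occurs in some $\bar P_w$, and fix such a $w$. By the choice of $y$, some $t_i^d$ occurs in $\bar P_1$, so $j\leq d$. Consider any non-constant monomial of $\bar P_w$. Let $t_i$ be its first variable, with exponent $r$. Set the earlier variables to zero, and specialize the later ones in $k$ so that the coefficient of $t_i^r$ remains non-zero. This shows that $t_i^r$ occurs in $\bar P_{\tilde w}$ for some $\tilde w\in\mathcal G$. Hence $r\geq j$.

The homogeneous part of degree $j$ of $\bar P_w$ is therefore $\sum_ic_it_i^j$, with $c_i\in k$ not all zero. Since $\bar P_w(s\bar b)$ is constant in $s$, we get $\sum_ic_i\bar b_i^{\,j}=0$. This contradicts the choice of $\theta$ and proves the claim.

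\medskip
By the claim, $f(u)\neq0$ and $\omega_1(f(u))=\omega_1(y)$. Moreover, $\omega(f(u(a)))=\omega(f(u))$ for every $a\in\mathcal O^n$ such that $\bar a$ is close enough to $\bar b$.

Now let $\tilde u\in\UB(\mathbb L)\setminus\{1\}$, with corresponding $\tilde u(t)$ and $\tilde y$. Let $y_0$ be whichever of $y,\tilde y$ has the smaller value for $\omega_1$. As above, $P(t)=y_0^{-1}f(u(t)\tilde u(t)^{-1})$ has coefficients in $\mathcal O$. If $\bar P(\bar b)=0$, the required inequality for $u\tilde u^{-1}$ holds strictly for $\omega_1$, hence for $\omega$. Otherwise, for $\bar a$ close to $\bar b$, replacing $b$ by $a$ changes none of the three values $\omega(f(u))$, $\omega(f(\tilde u))$ and $\omega(f(u\tilde u^{-1}))$. The inequality then follows from $(\mathrm P_\K)$. The same argument, with $u(t)=1$ and $y_0=\tilde y$, treats the case $u=1$.
\end{proof}

\begin{proposition}\label{propNecessary}
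Let $\G$ be any connected reductive $\K$-group. If the canonical family satisfies (V1), then condition (a) of Theorem~\ref{thmMain} holds.
\end{proposition}

\begin{proof}
We may assume $\G=\G^\flat$. By Lemma~\ref{lemZero}, it suffices to deduce $(\mathrm P_{\K^h})$ from $(\mathrm P_\K)$. The field $\K^h$ is the union of the Henselizations of the finitely generated subfields of $\K$. So we may assume that $\omega$ has finite rank $r$. Let $\omega_i$ be its coarsening of rank $i$.

We construct valued fields $\K=\K_0\subset\K_1\subset\dots\subset\K_r$ with value group $\Lambda$, such that $\K_i$ is Henselian for $\omega_i$. Suppose that $\K_i$ is constructed, with $i<r$. Let $k$ be its residue field for $\omega_i$. On $k$, the valuations $\omega$ and $\omega_{i+1}$ induce a valuation $\bar\omega$ and a valuation of rank one, which define the same topology. Let $k'$ be the Henselization of $k$ for the latter. It is separable algebraic over $k$, the field $k$ is dense in it, and $\bar\omega$ extends to it by continuity.

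Let $\K_{i+1}$ be the unramified extension of $(\K_i,\omega_i)$ with residue field $k'$, endowed with the composite of $\omega_i$ and $\bar\omega$. A composite of Henselian valuations is Henselian \cite[\S4.1]{EP}, so $\K_{i+1}$ is Henselian for $\omega_{i+1}$.

Lemma~\ref{lemStep} applies to every finite subextension of $\K_{i+1}/\K_i$. By induction, $(\mathrm P_{\K_r})$ holds. Since $\K_r$ is Henselian for $\omega$, it contains a copy of $\K^h$.
\end{proof}

\section{The building and axiom (CO)}\label{secCO}

We return to an arbitrary $\G$ and assume that $\varphi$ is a valuation. We choose the origin on one wall for each simple root $\alpha$, taking the wall of an element of $U_{2\alpha}$ if $2\alpha\in\Phi$. Then every $\varphi_\alpha$ takes the value $0$.

For a non-empty subset $\Omega\subset\A$, let $U_\Omega$ be the group generated by the root elements $u$ with $\Omega\subset D(u)$. Define $U_{\alpha,\Omega}$ and $U_\Omega^\pm$ in the same way, using only the root $\alpha$, or only the positive or negative roots for a given chamber. As in \cite{BT1,HIL}, set
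\[\I=\I(\K,\omega,\G)=(G\times\A)/\sim,\]
where $(g,x)\sim(h,y)$ if there is $n\in N$ with $y=\nu(n)x$ and $g^{-1}hn\in U_x$. We write $[g,x]$ for the class of $(g,x)$ and identify $x$ with $[1,x]$. The apartments are the sets $g\A$.

Since $\nu(m(u))=r_{\alpha,\varphi_\alpha(u)}$, the action $\nu$ is compatible with $\varphi$ in the sense of \cite[\S4.3]{HIL}. (The condition there that $\nu(m)$ have order two is to be read for the elements $m=m(u)$, as in \cite[\S7.4]{HIL}.) The following results of \cite[\S4.5, \S5.2, \S6]{HIL} hold for any generating root group datum with an $R$-valuation and a compatible action.
\begin{enumerate}[label=(B\arabic*)]
\item For every chamber, $U_\Omega=U_\Omega^+U_\Omega^-(N\cap U_\Omega)$. The group $N\cap U_\Omega$ is generated by the groups $N\cap\langle U_{\alpha,\Omega},U_{-\alpha,\Omega}\rangle$.
\item The group $U_\Omega$ fixes $\Omega$ pointwise and is transitive on the apartments containing $\Omega$. The stabilizer of $\A$ is $N$, which acts on it by $\nu$. The set of fixed points in $\A$ of a root element $u$ is $D(u)$.
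\item The set $\I$ satisfies (A1), (A2), (A3) and (GG). The standard distance of $\A$ extends to a $G$-invariant function on $\I\times\I$.
\end{enumerate}
Axiom (CO) is proved in \cite[\S9]{HIL} for quasi-split groups. The argument below uses only (B1)--(B3), so it applies to every valued root group datum.

\begin{proposition}\label{propCO}
The set $\I$ satisfies (CO). Hence it is an $R$-building.
\end{proposition}

\begin{proof}
Let $Q_+$ and $Q_-$ be sectors with opposite germs at $x$. After translating by $G$, we may assume that $x\in\A$ and that these germs are those of $x+C$ and $x-C$. We use the chamber $C$ to define positive roots. Choose a neighborhood $B$ of $x$ in $\A$ such that $B\cap(x\pm C)\subset Q_\pm$, and set $\Omega_\pm=\{x\}\cup(B\cap(x\pm C))$. Note that an element of $N$ fixing a non-empty open subset of $\A$ pointwise acts trivially on $\A$.

By (B2), $Q_+=g(x+C)$ for some $g\in U_{\Omega_+}$. Apply (B1) to the chamber $-C$. Since $U^+_{\Omega_+}$ fixes $x+C$, we get $Q_+=u^-(x+C)$ with $u^-\in U^-_{\Omega_+}$. In the same way, $Q_-=u^+(x-C)$ with $u^+\in U^+_{\Omega_-}$.

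A negative root element that fixes a point of $x+C$ has positive depth at $x$. The same is true of a positive root element that fixes a point of $x-C$. Hence $u^-,u^+\in U_{B'}$ for some neighborhood $B'$ of $x$. By (B1),
\[(u^-)^{-1}u^+=v^+v^-n,\]
where $v^\pm\in U_{B'}^\pm$ and $n$ acts trivially on $\A$. Since $v^\pm$ fixes $x\pm C$, we obtain $Q_+=u^-v^+(x+C)$ and $Q_-=u^-v^+(x-C)$. So both sectors lie in $u^-v^+\A$. This apartment is unique by (A2), because no half-apartment contains two opposite sectors.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmMain}, except (ii)]
Assume (a). By Proposition~\ref{propSufficient}, $\varphi$ is a compatible valuation, and so are its translates. This gives (b). Proposition~\ref{propCO}, (B2), (B3) and Lemma~\ref{lemUnique} give (c) and (i).

If (b) holds, then $\varphi$ satisfies (V1) by Lemma~\ref{lemUnique}. If (c) holds, then $\varphi_\alpha^{-1}([-\alpha(x),\infty])$ is the stabilizer of $x$ in $U_\alpha$, so $\varphi$ again satisfies (V1). In both cases, Proposition~\ref{propNecessary} gives (a).
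\end{proof}

\section{Projection maps}\label{secProjection}

It remains to prove part (ii) of Theorem~\ref{thmMain}. Schwer and Struyve \cite{SS} showed that the fibers of such projections are buildings. We give a direct argument, which also yields the product decomposition obtained in \cite[\S8]{HIL} for quasi-split groups.

Let $\pi$ denote reduction modulo $R_0$, both on $R$ and on $\A$. The valuation $\omega_1$ is non-trivial, since $\Lambda$ is cofinal in $R$. Its canonical family is $\pi\circ\varphi$, which inherits (V1) from $\varphi$. So $\omega_1$ satisfies (a), by Proposition~\ref{propNecessary}. The group $U_x$ is contained in the corresponding group for $\omega_1$ at the point $\pi(x)$. Hence
\[\pi([g,x])=[g,\pi(x)]\]
defines a surjective $G$-equivariant map.

\subsection{The product decomposition}

By equivariance, it suffices to consider the fiber over a point $X=[1,x_1]$. Let $\A_X\subset\A$ be the preimage of $x_1$. It is open, since $R_0\neq0$. Let $P$ be the group $U_{x_1}$ formed for $\omega_1$. It is generated by the root elements $u$ such that $D(u)$ meets $\A_X$. By the definition of $\sim$, we have $\pi^{-1}(X)=P\cdot\A_X$, and the apartments meeting this fiber are the $g\A$ with $g\in P$. Their traces on the fiber are the sets $g\A_X$.

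Let $\Phi_X$ be the set of roots $\alpha$ such that the wall of some $u\in U_\alpha\setminus\{1\}$ meets $\A_X$. For such a $u$, the element $m(u)$ stabilizes $\A_X$. So $\Phi_X$ is stable under its own reflections, by \eqref{eqDepth}, and it is a root system. The space $V\otimes\Q$ is the direct sum of the span of the coroots of $\Phi_X$ and of $\Phi_X^\perp\otimes\Q$. After choosing a base point, this gives
\[\A_X=\B\times Y,\qquad Y=\Phi_X^\perp\otimes R_0,\]
where $\B$ is an apartment over $R_0$ with root system $\Phi_X$. We make two observations.
\begin{enumerate}
\item Each $D(u)\cap\A_X$ is empty, or equal to $\A_X$, or the product of a half-apartment of $\B$ with $Y$. In particular, for $x=(b,y)$, the group $U_x$ depends only on $b$.
\item The group $N\cap P$ acts on $\B\times Y$ through the first factor, with linear parts in the Weyl group of $\Phi_X$. It suffices to check this on the generating subgroups given by (B1) for $\omega_1$. Those attached to a root $\alpha\notin\Phi_X$ lie in $U_{\A_X}$, so they act trivially on $\A_X$. For the others, apply Lemma~\ref{lemReflection}.
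\end{enumerate}
Since $U_x\subset P$ for $x\in\A_X$, the restriction of $\sim$ to $P\times\A_X$ involves only elements $n\in N\cap P$. The two observations therefore give
\[\pi^{-1}(X)=\I_X\times Y,\qquad\text{where }\I_X=(P\times\B)/\sim.\]

\subsection{The building axioms for the fibers}

The apartments of $\I_X$ are the sets $g\B$ with $g\in P$, and (A1) holds with the group $\nu(N\cap P)$. Suppose that $g\in P$ and that $\Omega=\A\cap g\A$ meets $\A_X$. By (B2), $g=un$ with $u\in U_\Omega\subset P$ and $n\in N\cap P$. Together with the first observation, this gives (A2). Axiom (A3) follows from (A3) for $\I$.

Let $b+C_0$ be a sector of $\B$, and set $x=(b,0)$. Choose a vector chamber $C$ of $\A$ on which the roots of $\Phi_X$ have the same signs as on $C_0$. By (A2) for $\I$ and the first observation, an apartment of $\I$ that contains $x+C$ also contains $(b+C_0)\times Y$. Likewise, an apartment containing the germ of $x+C$ contains the product of the germ of $b+C_0$ with $Y$. So (GG) for $\I$ implies (GG) for $\I_X$.

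Finally, consider two sectors of $\I_X$ with opposite germs. After translating by $P$, we may assume that these germs are those of $b\pm C_0$. By (B2), the sectors are $g_\pm(b\pm C_0)$, where $g_\pm\in P$ fixes the product of the corresponding germ with $Y$. The sectors $g_\pm(x\pm C)$ of $\I$ then have opposite germs at $x$. By Proposition~\ref{propCO}, they lie in a common apartment, and its trace gives an apartment of $\I_X$ containing $g_\pm(b\pm C_0)$. It is unique by (A2). Thus $\I_X$ satisfies (CO) and is an $R_0$-building. This completes the proof of Theorem~\ref{thmMain}. \qed

\end{document}
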